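# An exact stability criterion for stabilizer Hamiltonians, and long-range stability of non-Abelian topological order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a family of low-density parity-check (LDPC) stabilizer Hamiltonians to keep its gap and ground-state degeneracy under weak perturbations. In particular, stability under local perturbations that commute with the checks implies stability under all weak few-body perturbations, including all-to-all ones. We also prove that every lattice commuting-projector model with local topological order, Abelian or not, is stable under all weak summable long-range few-body interactions, with exponentially small splitting. Both results come from extending Yarotsky's $\ell^1$ estimate for creation operators from product states to codes.

## 1. Setting and previous work

Let $\Lambda$ be a set of $n$ sites, each carrying a finite-dimensional Hilbert space. Let
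$$H_0=\sum_aQ_a,$$
where the *checks* $Q_a$ are commuting orthogonal projectors. Each check acts on at most $q$ sites, and at most $q$ checks act on each site.

Two sites are *adjacent* if they are equal or share a check. Each site is adjacent to at most $\Delta=q^2$ sites. Connectedness refers to this graph.

For a set $s$ of checks put
$$P^s=\prod_{a\in s}Q_a\prod_{a\notin s}(1-Q_a).$$
Call $s$ a *syndrome* if $P^s\neq0$. We assume $P:=P^\emptyset\ne0$ and write $\omega(O)=\operatorname{tr}(PO)/\operatorname{tr}P$.

A *perturbation* is a sum $V=\sum_{X\neq\emptyset}V_X$, with $V_X$ Hermitian and supported on $X$. Its strength is
$$\|V\|_\kappa=\max_{x\in\Lambda}\sum_{X\ni x}e^{\kappa|X|}\|V_X\|.$$
The sets $X$ need not be connected or of small diameter. Every few-body interaction of bounded strength per site is allowed. This includes couplings decaying as $|x-y|^{-\alpha}$ in $D$ dimensions, for any $\alpha>D$.

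**Definition.** A sequence $H_0^{(i)}$ with fixed $q$ is *stable* if there are $\kappa,\varepsilon_0,\gamma>0$ and $\eta_i\to0$ with the following property. For all large $i$ and all $V$ with $\|V\|_\kappa\le\varepsilon_0$, the lowest $\operatorname{rank}P$ eigenvalues of $H_0^{(i)}+V$ lie in an interval of length $\eta_i$, and all other eigenvalues lie at least $\gamma$ above them.

The best previous results are as follows.

- Bravyi, Hastings and Michalakis [2, 3] treated lattice commuting-projector models that satisfy two conditions, TQO-1 and TQO-2. They allow exponentially decaying perturbations and bound the splitting by a stretched exponential.
- Michalakis and Zwolak [4] (see also [5]) treated frustration-free models. Power-law perturbations are allowed only for sufficiently large exponents, and the splitting bound is then polynomial.
- Lapa and Levin [6] treated summable long-range symmetric perturbations of Ising-type models.
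- Following Lavasani et al. [7], De Roeck et al. [8] treated LDPC stabilizer codes of at least logarithmic distance that satisfy a graph version of TQO-2. The splitting is exponentially small, but the perturbation must be local on the graph.
- Yin and Lucas [9] allowed geometrically nonlocal perturbations of stabilizer codes. They assume *check soundness*: below a weight cutoff, a stabilizer of weight $m$ is a product of $O(m^a)$ checks. They need $a<2$ on general graphs, while any $a$ suffices on lattices.

The recent thermal stability theorem [10] also assumes conditions of TQO type.

To my knowledge, two problems have remained open. The first is the question posed in [9]: when does a code define a stable phase? The theorems above give sufficient conditions only. The second is whether non-Abelian models, such as string nets and quantum doubles, survive all weak summable long-range interactions. We settle the first problem for LDPC stabilizer Hamiltonians, and the second for all commuting-projector models satisfying TQO-1 and TQO-2.

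## 2. Results

In a *stabilizer Hamiltonian* the sites are qubits and each $g_a=1-2Q_a$ is a Pauli string up to sign. Products of the $g_a$ are *stabilizers*. Write $|E|$ for the weight of a Pauli string $E$. Define:

- $\mathcal S$, the set of stabilizers other than $1$ that have connected support;
- $\mathcal L$, the set of Pauli strings with connected support that commute with all checks and are not stabilizers up to sign.

Put $\lambda_\mu=\sum_{E\in\mathcal L}e^{-\mu|E|}$. Let $K_\mu$ be the least $K\ge0$ such that
$$\sum_{S\in\mathcal S}e^{-\mu|S|}\,\frac{1-S}{2}\le KH_0.\tag{1}$$
Say that a syndrome $s$ *violates* $S$ if $SP^s=-P^s$. Then (1) says that, for each $s$, the sum of $e^{-\mu|S|}$ over the violated $S\in\mathcal S$ is at most $K|s|$.

**Theorem 1.** For a sequence of stabilizer Hamiltonians with fixed $q$, the following are equivalent.

- (a) The sequence is stable.
- (b) It is stable under those perturbations in which every $X$ is connected and every $V_X$ commutes with all checks.
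- (c) For some $\mu\ge0$, the numbers $K_\mu$ are bounded along the sequence and $\lambda_\mu\to0$.

Section 7 deduces that the codes of [8] are stable under nonlocal perturbations. It also shows that neither the graph version of TQO-2 nor check soundness is necessary.

Say that $H_0+V$ has *$(c,\eta)$-bands* if there is a real $E_0$ such that:

- the lowest $\operatorname{rank}P$ eigenvalues are within $\eta$ of $E_0$;
- every other eigenvalue is within $ck+\eta$ of $E_0+k$, for some nonzero eigenvalue $k$ of $H_0$.

**Theorem 2.** Let $\Lambda=(\mathbb Z/L\mathbb Z)^D$ with the sup metric. Let the checks be arbitrary commuting projectors of diameter at most $r$, where $r\ge1$. Suppose that
$$P^sOP^s=\omega(O)P^s\tag{2}$$
whenever $O$ is supported in a cube of side at most $L_*$ and no check of $s$ is within distance $r$ of that cube.

Then there are $\varepsilon_0,C>0$, depending only on $q,r,D$, such that $\varepsilon:=\|V\|_{q+5}\le\varepsilon_0$ implies that $H_0+V$ has $(C\varepsilon,\ 2\varepsilon L^De^{-L_*/(3r)})$-bands.

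Condition (2) follows from TQO-1 and TQO-2 by [3, Corollary 1], after changing $r$ and $L_*$ by constants. It therefore holds for Kitaev's quantum doubles [11] and Levin–Wen models [12]. For such non-stabilizer models, the exponential splitting bound improves on [2–5] even when $V$ has finite range.

Both theorems follow from a normal form. Let $\mathcal A_X$ be the algebra generated by the operators on $X$ and the checks touching $X$. Say that $X$ *sees* $s$ if (2) fails for some $O\in\mathcal A_X$.

**Theorem 3.** Fix $K\ge1$, $\mu\ge0$ and an integer $p\ge0$. Assume one of the following.

- **(S)** $H_0$ is a stabilizer Hamiltonian with $K_\mu\le K$. Put $\lambda=\lambda_\mu$.
- **(C)** There is $d>0$ with this property. For every syndrome $s$, including $\emptyset$, and every integer $1\le m\le d$, some set of at most $Km^p|s|$ sites meets every connected set of size at most $m$ that sees $s$. Put $\lambda=ne^{-\mu d}$.

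There are $\varepsilon_0,C>0$, depending only on $q,K,p$, such that the following holds. If $\varepsilon:=\|V\|_{\mu+q+4}\le\varepsilon_0$, then for some unitary $U$ and real $E_0$,
$$U(H_0+V)U^\dagger=E_0+H_0+M+R.$$
Here $M$ and $R$ are Hermitian, $\|R\|\le2\varepsilon\lambda$, and for every vector $\psi$,
$$\sum_s\|P^sM\psi\|\le C\varepsilon\sum_s|s|\,\|P^s\psi\|.\tag{3}$$
Moreover, $H_0+V$ has $(C\varepsilon,2\varepsilon\lambda)$-bands.

**The idea.** For a perturbed product Hamiltonian, Yarotsky [1] writes excitations as creation operators applied to the dressed ground state, and measures them in an $\ell^1$ norm. The perturbation acts by a commutator whose size is proportional to the number of excited sites. This factor cancels against the energy denominator.

With topological order the cancellation seems to fail, because a long string operator can have energy 2. We restore it by counting only the terms that distinguish the excited state from the ground state (Lemma 4). This count gives both the convergence of the dressing and the bound (3).

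The iteration of local rotations follows [2, 8, 9]. The grading by syndrome appears in [9], and the separate bookkeeping of stabilizers is in the spirit of [8].

In Sections 3–5, $C$ denotes constants depending only on $q,K,p$.

## 3. Terms and their splitting

The algebra $\mathcal A_X$ commutes with every check not touching $X$. It commutes with $\mathcal A_Y$ if no site of $X$ is adjacent to a site of $Y$.

Let $P_X$ be the product of $1-Q_a$ over the checks touching $X$. Every element of $P_X\mathcal A_XP_X$ commutes with all checks.

**Lemma 1.** If $X$ sees $s$, then some connected component of $X$ sees $s$ or sees $\emptyset$.

*Proof.* Suppose the components $X_1,\dots,X_k$ see neither. Taking $O=P_{X_i}$ in (2) gives $P_{X_i}P^s=P^s$.

Products $O=O_1\cdots O_k$ with $O_i\in\mathcal A_{X_i}$ span $\mathcal A_X$. The operator $N_i=P_{X_i}O_iP_{X_i}$ commutes with $P^s$, so $N_iP^s=\omega(N_i)P^s$. Hence
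$$P^sOP^s=P^sN_1\cdots N_kP^s=\prod_i\omega(N_i)\,P^s.$$
The same computation with $\emptyset$ in place of $s$ shows that the scalar is $\omega(O)$. ∎

An operator $O$ has *charge* $\sigma$ if it anticommutes with $g_a=1-2Q_a$ for $a\in\sigma$ and commutes with the other $g_a$. Then $OP^s=P^{s\triangle\sigma}O$. We call $O$ *neutral* if $\sigma=\emptyset$ and *charged* otherwise. A charged operator has $\omega(O)=0$.

### Terms

A *term* is a triple $\tau=(X,G,O)$. It consists of a *core* $X\subset\Lambda$, a set $G$ of stabilizers, and an operator $O$. Its support, which must be nonempty, and its length are
$$\operatorname{supp}\tau=X\cup\bigcup_{S\in G}\operatorname{supp}S,\qquad \ell(\tau)=|X|+\sum_{S\in G}|S|.$$
We impose the following requirements.

- In case (C), $G=\emptyset$, and $O\in\mathcal A_X$ has a definite charge.
- In case (S), $G\subset\mathcal S$ and $O=EF$. Here $E$ is a Pauli string supported in $X$. The factor $F$ lies in the unital algebra $\mathcal F_\tau$ generated by $G$ and the checks touching $\operatorname{supp}\tau$.

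In case (S), $F$ acts as a scalar $F(s)$ on each syndrome space. Conjugation by any Pauli string preserves $\mathcal F_\tau$.

In both cases $O\in\mathcal A_{\operatorname{supp}\tau}$ has a definite charge. The adjoint $(X,G,O^\dagger)$ and the commutator $(X\cup X',G\cup G',[O,O'])$ are again terms. We use the same letter for a term and its operator, write $X(\tau)$ for the core, and omit terms whose operator is zero.

An *interaction* $\Phi$ is a countable list of terms with summable operator norms. Its operator is the sum of its terms, and interactions are added by concatenating lists. Put
$$\|\Phi\|_\kappa=\max_x\sum_{\tau\in\Phi:\ x\in\operatorname{supp}\tau}e^{\kappa\ell(\tau)}\|\tau\|.$$

Let $\operatorname{ad}_A\Phi$ be the list of commutators $[t,\tau]$, over all $t\in A$ and $\tau\in\Phi$ whose supports contain adjacent sites. All other pairs commute, so its operator is $[A,\Phi]$. The next bound is standard; compare [13].

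**Lemma 2.** For $0<\delta\le\kappa$ and $k\ge1$,
$$\frac1{k!}\|\operatorname{ad}_A^k\Phi\|_{\kappa-\delta}\le\Big(\frac{4\Delta\|A\|_\kappa}{\delta}\Big)^k\|\Phi\|_\kappa.$$

*Proof.* A site in the support of $[t,\tau]$ lies in the support of $t$ or of $\tau$. In the first case, sum over $\tau$ first. Its support must contain one of at most $\Delta\ell(t)$ sites. The second case is symmetric. Since $\ell e^{-\eta\ell}\le1/(e\eta)$, we obtain
$$\|\operatorname{ad}_A\Phi\|_{\kappa-\eta}\le\frac{4\Delta}{e\eta}\|A\|_\kappa\|\Phi\|_\kappa.$$
Apply this $k$ times with $\eta=\delta/k$, and use $(k/e)^k\le k!$. ∎

### Three kinds of term

A **creation term** is a charged term $(X,\emptyset,b)$ with $b=bP_X$. Its charge $\sigma$ consists of checks touching $X$. For $a\in\sigma$ we have $bQ_a=0$ and $Q_ab=b$. Therefore
$$Pb=0,\qquad bP=P^\sigma bP,\qquad [H_0,b]=|\sigma|\,b.\tag{4}$$

An **inert term** is a term $w$ with $wP=Pw=\omega(w)P$ that meets one further requirement. In case (C), $|X(w)|\le d$. In case (S), either $w$ is charged or $w\in\mathcal F_w$. The adjoint of an inert term is inert.

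An **error term** is, in case (C), a term with $|X|>d$. In case (S), it is a neutral term $EF$ in which the restriction of $E$ to some connected component of its support belongs to $\mathcal L$.

**Lemma 3.** Suppose $\tau=(X,G,O)$ is not an error term.

1. If $O$ is neutral, it is the operator of an inert term with the same support and no greater length.
2. If $O$ is charged, then $O=b_1+b_2^\dagger+w$. Here $(X,G,w)$ is inert, $b_1$ and $b_2$ are creation terms with core $X$, and
$$\|b_1\|=\|OP\|,\qquad\|b_2\|=\|O^\dagger P\|,\qquad\|w\|\le3\|O\|.$$

*Proof.* (1) In case (C), no connected set of size at most $d$ sees $\emptyset$. By Lemma 1, $X$ does not see $\emptyset$. Since $O$ commutes with $P$, the term is inert.

In case (S), factor $E=E_1\cdots E_k$ over the components of its support. A check touches at most one component, so each $E_i$ commutes with all checks. Since $\tau$ is not an error term, $E_i=\pm S_i$ with $S_i\in\mathcal S$. The term
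$$(X\setminus\operatorname{supp}E,\ G\cup\{S_1,\dots,S_k\},\ O)$$
has the required properties.

(2) We construct creation terms with $b_1P=OP$, $b_2P=O^\dagger P$ and the stated norms.

In case (S), let $\sigma$ be the charge of $E$, and take
$$b_1=F(\emptyset)EP_X,\qquad b_2=\overline{F(\sigma)}\,EP_X.$$
Both $b_1$ and $b_2^\dagger$ lie in $E\mathcal F_\tau$.

In case (C), the map $N\mapsto NP$ is a $*$-homomorphism on the finite-dimensional $C^*$-algebra $P_X\mathcal A_XP_X$. Its kernel is generated by a central projection, which we write as $P_X-\Pi_X$. Thus $\Pi_XP=P$, and $\|N\Pi_X\|=\|NP\|$ throughout this algebra. Taking $N=P_XO^\dagger OP_X$ gives $\|O\Pi_X\|=\|OP\|$, and likewise for $O^\dagger$. Set
$$b_1=O\Pi_X,\qquad b_2=O^\dagger\Pi_X.$$

In both cases $w=O-b_1-b_2^\dagger$ defines a term $(X,G,w)$ with the same charge as $O$. By (4), $wP=w^\dagger P=0$, so it is inert. ∎

The creation terms in part 2 do not inherit $G$. This is what allows a fixed exponential weight in (1).

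Apply Lemma 3 to every non-error term of an interaction $\Phi$, and write $\operatorname{Re}O=(O+O^\dagger)/2$. We get
$$\operatorname{Re}\Phi=\operatorname{Re}\big(B(\Phi)+W(\Phi)+R(\Phi)\big),$$
where the three lists contain the creation terms $b_1,b_2$, the inert terms and the error terms, respectively. They satisfy
$$\|B(\Phi)\|_\kappa\le2\|\Phi\|_\kappa,\qquad\|W(\Phi)\|_\kappa\le3\|\Phi\|_\kappa,\qquad\|R(\Phi)\|\le\lambda\|\Phi\|_\mu.\tag{5}$$

The last bound is in operator norm. In case (C) it follows by summing over sites, since error terms have length greater than $d$. In case (S), the terms whose support contains that of a given $E\in\mathcal L$ have total norm at most $e^{-\mu|E|}\|\Phi\|_\mu$, and we sum over $E$.

## 4. The main estimates

An inert term $w$ *detects* $s$ if $(w-\omega(w))P^s\ne0$ or $(w-\omega(w))^\dagger P^s\ne0$.

**Lemma 4.** Let $W$ be a list of inert terms, let $\kappa\ge\mu$, and let $0<\delta\le1$. For every set $s$ of checks,
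$$\sum_{w\in W\text{ detecting }s}e^{\kappa|X(w)|}\|w\|\le C\delta^{-p-1}\,|s|\,\|W\|_{\kappa+\delta}.$$

*Proof.* We may assume that $s$ is a syndrome.

*Case (S).* Suppose that no check of $s$ touches $\operatorname{supp}w$, and that $s$ violates no element of the set $G$ of $w$. Then $F(s)=F(\emptyset)$ for all $F\in\mathcal F_w$.

If $w\in\mathcal F_w$, this gives $wP^s=\omega(w)P^s$. If $w=EF$ is charged, then $wP=0$ forces $F(\emptyset)=0$, so $wP^s=0$. The same holds for $w^\dagger$. Thus $w$ does not detect $s$.

It remains to sum over the other terms. Those touched by a check of $s$ contribute at most $q|s|\,\|W\|_\kappa$.

A term with $S\in G$ has $|X(w)|\le\ell(w)-|S|$, and its support contains that of $S$. So the terms containing a fixed $S$ contribute at most $e^{-\kappa|S|}\|W\|_\kappa$. By (1), the sum over violated $S$ is at most $K|s|\,\|W\|_\kappa$.

*Case (C).* Let $O$ be $w-\omega(w)$ or its adjoint, so that $OP=0$. If $X(w)$ does not see $s$, then
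$$P^sO^\dagger OP^s=\omega(O^\dagger O)P^s=0,$$
and $w$ does not detect $s$.

By Lemma 1, the core of a detecting term therefore has a component that sees $s$. If $|X(w)|=m$, the core meets the set of at most $Km^p|s|$ sites supplied by (C). The sum is thus at most
$$K|s|\,\|W\|_{\kappa+\delta}\sum_{m\ge1}m^pe^{-\delta m}\le C\delta^{-p-1}|s|\,\|W\|_{\kappa+\delta}.\qquad∎$$

Given a list $B$ of creation terms, define its *generator* $A$ as follows. For each $b\in B$, of charge $\sigma$, include the two terms
$$t=\frac{b}{2|\sigma|}\qquad\text{and}\qquad -t^\dagger.$$
By (4),
$$A^\dagger=-A,\qquad[A,H_0]=-\operatorname{Re}B,\qquad\|A\|_\kappa\le\|B\|_\kappa.\tag{6}$$

The next lemma improves on Lemma 2 by losing nothing in the decay rate of $B$.

**Lemma 5.** With $W,\kappa,\delta$ as in Lemma 4, and $A$ the generator of $B$,
$$\|B(\operatorname{ad}_AW)\|_\kappa\le C\delta^{-p-1}\|W\|_{\kappa+\delta}\|B\|_\kappa.$$

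*Proof.* Fix $b\in B$ of charge $\sigma$ and $w\in W$ with adjacent supports. By (4) and inertness,
$$P[t,w]=0,\qquad[t,w]P=-(w-\omega(w))P^\sigma tP.$$
The adjoint of $[-t^\dagger,w]$ is $[t,w^\dagger]$, which satisfies the same identities with $w^\dagger$ in place of $w$.

By Lemma 3, the creation terms produced by this pair have three properties:

- they vanish unless $w$ detects $\sigma$;
- their norms sum to at most $2\|b\|\|w\|/|\sigma|$;
- their support is $X(b)\cup X(w)$, and their length is at most $|X(b)|+|X(w)|$.

Fix a site $x$. For pairs with $x\in X(b)$, sum over $w$ using Lemma 4. Its factor $|\sigma|$ cancels the denominator. These pairs contribute at most $C\delta^{-p-1}\|W\|_{\kappa+\delta}\|B\|_\kappa$.

For pairs with $x\in X(w)$, sum over $b$ using adjacency alone. These pairs contribute at most
$$2\Delta\|B\|_\kappa\sum_{w:\ x\in\operatorname{supp}w}\ell(w)e^{\kappa\ell(w)}\|w\|\le2\Delta\delta^{-1}\|W\|_{\kappa+\delta}\|B\|_\kappa.\qquad∎$$

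## 5. Proof of Theorem 3

**Initial decomposition.** In case (S), expand each $V_X$ in the $4^{|X|}$ Pauli strings on $X$. In case (C), apply the maps $O\mapsto(O\pm g_aOg_a)/2$ for all checks touching $X$. This splits $V_X$ into at most $2^{q|X|}$ elements of $\mathcal A_X$ of definite charge.

Each piece has norm at most $\|V_X\|$. Give it core $X$ and $G=\emptyset$. We obtain an interaction $\Phi_0$ with operator $V$ and $\|\Phi_0\|_{\mu+2}\le\varepsilon$.

**Iteration.** Given $\Phi_j$, put $B_j=B(\Phi_j)$, $W_j=W(\Phi_j)$ and $W_{\le j}=W_0+\dots+W_j$. Let $A_j$ be the generator of $B_j$, and define
$$\Phi_{j+1}=\sum_{k\ge1}\frac1{k!}\operatorname{ad}_{A_j}^kW_{\le j}+\sum_{k\ge1}\frac{k}{(k+1)!}\operatorname{ad}_{A_j}^kB_j.\tag{7}$$
Since $A_j$ is anti-Hermitian, $[A_j,\cdot]$ commutes with $\operatorname{Re}$. Expanding the conjugation and using (6) gives
$$e^{A_j}\big(H_0+\operatorname{Re}(W_{\le j}+B_j)\big)e^{-A_j}=H_0+\operatorname{Re}(W_{\le j}+\Phi_{j+1}).$$
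Set $U_0=1$ and $U_{j+1}=e^{A_j}U_j$. By induction and (5),
$$U_j(H_0+V)U_j^\dagger=H_0+\operatorname{Re}(W_{\le j}+B_j)+R_j,\qquad\|R_j\|\le\lambda\sum_{i\le j}\|\Phi_i\|_\mu.\tag{8}$$
Here $R_j$ collects the real parts of the error terms, conjugated by the subsequent unitaries.

**Convergence.** Put
$$\delta_j=2^{-j},\qquad\kappa_j=\mu+2^{1-j},\qquad\theta=2^{-p-3},$$
so that $\kappa_{j+1}=\kappa_j-\delta_j$. We claim that, for small $\varepsilon_0$,
$$\|\Phi_j\|_{\kappa_j}\le\varepsilon(2\theta)^j,\qquad\|B_j\|_{\kappa_j}\le2\varepsilon\theta^j.\tag{9}$$
This holds for $j=0$. Assume it holds up to $j$. By (5),
$$\|W_{\le j}\|_{\kappa_j}\le4\varepsilon,\qquad\sum_{i\le j}\delta_i^{-p-1}\|W_i\|_{\kappa_i}\le3\varepsilon\sum_{i\ge0}2^{-i}=6\varepsilon.\tag{10}$$
Also, for small $\varepsilon_0$,
$$\xi:=4\Delta\|A_j\|_{\kappa_j}/\delta_j\le8\Delta\varepsilon(2\theta)^j\le\tfrac12.$$
Lemma 2 applied to (7) gives
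$$\|\Phi_{j+1}\|_{\kappa_{j+1}}\le2\xi(4\varepsilon+2\varepsilon)\le96\Delta\varepsilon^2(2\theta)^j.$$
This proves the first bound of (9) at $j+1$, provided $96\Delta\varepsilon_0\le2\theta$.

For the second bound, write $\Phi_{j+1}=\operatorname{ad}_{A_j}W_{\le j}+\Psi$. By Lemma 2 and $4\theta^2\le\theta$,
$$\|\Psi\|_{\kappa_{j+1}}\le2\xi^2\cdot4\varepsilon+2\xi\cdot2\varepsilon\theta^j\le C\varepsilon^2\theta^j.$$
Apply Lemma 5 to each $W_i$ separately, with $\kappa=\kappa_{j+1}$ and $\delta=\delta_i$. Since $\kappa_{j+1}+\delta_i\le\kappa_i$ for $i\le j$, the bounds (10) give
$$\|B(\operatorname{ad}_{A_j}W_{\le j})\|_{\kappa_{j+1}}\le C\varepsilon\|B_j\|_{\kappa_j}.$$
Together with (5), these estimates yield $\|B_{j+1}\|_{\kappa_{j+1}}\le C\varepsilon^2\theta^j$, with $C$ independent of $j$. This is at most $2\varepsilon\theta^{j+1}$ for small $\varepsilon_0$, which proves (9).

The operator norm of an interaction $\Phi$ is at most $n\|\Phi\|_0$. Hence $U_j$ converges to a unitary $U$, the operators $B_j$ tend to zero, and $W=\sum_jW_j$ converges absolutely. By (8), $R_j$ converges to a Hermitian $R$ with $\|R\|\le2\varepsilon\lambda$. The normal form holds with
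$$E_0=\operatorname{Re}\omega(W),\qquad M=\operatorname{Re}\sum_{w\in W}(w-\omega(w)).$$

**The relative bound.** Each $w-\omega(w)$ has a definite charge. So it and its adjoint map each syndrome space into a single syndrome space. Therefore
$$\sum_s\|P^sM\psi\|\le\sum_s\|P^s\psi\|\sum_{w\text{ detecting }s}2\|w\|.$$
Apply Lemma 4 to each $W_i$ with $\kappa=\mu$ and $\delta=\delta_i$. By (10), the inner sum is at most $C\varepsilon|s|$. This proves (3).

**The spectrum.** We have $MP=PM=0$, so $H_0+M$ vanishes on $\operatorname{Ran}P$ and preserves its orthogonal complement. Suppose $(H_0+M)\psi=z\psi$ with $P\psi=0$ and $\psi\ne0$. Then (3) gives
$$\sum_{s\ne\emptyset}\big|z-|s|\big|\,\|P^s\psi\|\le C\varepsilon\sum_{s\ne\emptyset}|s|\,\|P^s\psi\|.$$
Hence $\big|z-|s|\big|\le C\varepsilon|s|$ for some nonempty syndrome $s$. Taking $C\varepsilon_0\le1/2$ ensures $z\ge1/2$.

By Weyl's inequality, adding $R$ moves each ordered eigenvalue by at most $2\varepsilon\lambda$. This gives the bands. ∎

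## 6. Proofs of Theorems 1 and 2

A connected set of $m$ sites containing $x$ is covered by a walk of length $2(m-1)$ from $x$. So at most $(3\Delta^2)^m$ Pauli strings have a connected support of size $m$ containing $x$. With $\mu_0=\log(6\Delta^2)$ this gives
$$\sum_{E:\ \operatorname{supp}E\text{ connected},\ x\in\operatorname{supp}E}e^{-\mu_0|E|}\le1.\tag{11}$$

**Proof of Theorem 1.** Theorem 3 in case (S) gives (c)⇒(a). The implication (a)⇒(b) is trivial.

Assume (b), with constants $\kappa,\varepsilon_0,\gamma,\eta_i$, and let $i$ be large. Let $V$ be a perturbation allowed in (b), with $\|V\|_\kappa\le\varepsilon_0$.

For $0\le u\le1$, let $P(u)$ be the spectral projector for the lowest $\operatorname{rank}P$ eigenvalues of $H_0+uV$. It is continuous in $u$, because the gap stays open, and it commutes with $P$. The integer $\operatorname{tr}(P(u)P)$ is therefore constant. Since $P(0)=P$, we get $P(1)=P$.

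Put $\mu=\kappa+\mu_0$. By (11), both perturbations below have $\|V\|_\kappa\le\varepsilon_0$. First take
$$V=-\varepsilon_0\sum_{S\in\mathcal S}e^{-\mu|S|}\frac{1-S}2.$$
Then $H_0+V$ vanishes on $\operatorname{Ran}P$, which is its lowest spectral subspace. So $H_0+V\ge0$, that is, $K_\mu\le1/\varepsilon_0$.

Next take
$$V=\varepsilon_0\sum_{E\in\mathcal L}\zeta_Ee^{-\mu|E|}E,\qquad\zeta_E=\pm1.$$
The projector $P$ is the average of the stabilizer group, so $\omega(V)=0$. The average of $\omega(V^2)$ over independent uniform signs is $\varepsilon_0^2\lambda_{2\mu}$.

For some choice of signs, the restriction of $H_0+V$ to $\operatorname{Ran}P$ is therefore traceless and has an eigenvalue of modulus at least $\varepsilon_0\sqrt{\lambda_{2\mu}}$. Hence $\varepsilon_0\sqrt{\lambda_{2\mu}}\le\eta_i\to0$. Since $K_{2\mu}\le K_\mu$, condition (c) holds with $2\mu$. ∎

**Proof of Theorem 2.** We verify (C) with $d=L_*/(3r)$ and $p=D$.

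Let $X$ be connected, with $|X|\le m\le d$, and let $x\in X$. The algebra $\mathcal A_X$ is supported in the cube of radius $rm$ about $x$. Its side is at most $2rm+1\le L_*$.

If $X$ sees $s$, then by (2) the site $x$ lies within distance $r(m+1)$ of a check of $s$. There are at most $q(5rm)^D|s|$ such sites. So (C) holds with $K=q(5r)^D$. Apply Theorem 3 with $\mu=1$. ∎

## 7. Consequences and scope

Consider stabilizer codes with $n\to\infty$ and distance at least $c\log n$. By (11), the sum of $e^{-\mu|E|}$ over connected Pauli strings of weight at least $c\log n$ is at most $n^{1-c(\mu-\mu_0)}$, for $\mu\ge\mu_0$. For large $\mu$ this tends to zero. Thus $\lambda_\mu\to0$, and only stabilizers of weight below $c\log n$ matter in (1).

**Codes with the graph version of TQO-2.** Suppose each $S\in\mathcal S$ of weight $m<c\log n$ is a product of checks within graph distance $c'm$ of its support. The hypotheses of [8] imply this for suitable $c,c'$.

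If $s$ violates $S$, then the support of $S$ contains one of at most $q|s|\Delta^{c'm}$ sites. By (11), these stabilizers contribute at most $q$ to $K_\mu$ once $\mu\ge\mu_0+c'\log\Delta$. So these codes are stable under geometrically nonlocal perturbations, with no further soundness assumption.

**Locally testable codes.** Suppose every syndrome $s$ is the charge of a Pauli string of weight at most $K|s|$. Every stabilizer violated by $s$ meets the support of that string, so (11) gives $K_{\mu_0}\le K$. Such codes are stable whenever their distance is at least $c\log n$.

**The earlier hypotheses are not necessary.** Put qubits on the vertices of a complete binary tree of depth $h$. Use checks with $g_a=Z_uZ_v$ on the edges and $g_a=Z_v$ on the leaves. Here $\mathcal L=\emptyset$.

Every syndrome $s$ arises by flipping a set $Y$ of vertices. Consider a component of $Y$ with $m$ vertices, $l$ of them leaves of the tree. It violates $l$ leaf checks and $2(m-l)-(m-1)\ge0$ downward edges. These add up to $m-l+1\ge m/2$ violated checks.

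Hence $|Y|\le2|s|$ and $K_{\mu_0}\le2$, so the family is stable. However, $Z_{\rm root}$ is a stabilizer of weight one, and any product of checks equal to it contains a path from the root to a leaf. So both check soundness and the graph version of TQO-2 fail as $h\to\infty$. Adding a decoupled toric code of growing size gives such an example with encoded qubits.

**Scope.** As in [8, 9], perturbations must decay exponentially in the number of sites on which a term acts. The necessity proof in Theorem 1 uses such tails, and does not characterize stability under strictly bounded-range perturbations alone. For non-stabilizer models, condition (C) is proved sufficient only.

## References

1. D. A. Yarotsky, *Quasi-particles in weak perturbations of non-interacting quantum lattice systems*, arXiv preprint, November 2004.
2. S. Bravyi, M. B. Hastings, S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. 51, 093512 (2010).
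3. S. Bravyi, M. B. Hastings, *A short proof of stability of topological order under local perturbations*, Commun. Math. Phys. 307, 609 (2011); arXiv:1001.4363.
4. S. Michalakis, J. P. Zwolak, *Stability of frustration-free Hamiltonians*, Commun. Math. Phys. 322, 277 (2013).
5. B. Nachtergaele, R. Sims, A. Young, *Quasi-locality bounds for quantum lattice systems. Part II*, Ann. Henri Poincaré 23, 393; arXiv:2010.15337.
6. M. F. Lapa, M. Levin, *Stability of ground state degeneracy to long-range interactions*, arXiv:2107.11396.
7. A. Lavasani, M. J. Gullans, V. V. Albert, M. Barkeshli, *On stability of k-local quantum phases of matter*, arXiv:2405.19412.
8. W. De Roeck, V. Khemani, Y. Li, N. O'Dea, T. Rakovszky, *LDPC stabilizer codes as gapped quantum phases: stability under graph-local perturbations*, PRX Quantum 6 (2025); arXiv:2411.02384.
9. C. Yin, A. Lucas, *Low-density parity-check codes as stable phases of quantum matter*, PRX Quantum 6 (2025); arXiv:2411.01002.
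10. C. Yin, Y. Li, V. Khemani, T. Rakovszky, *Provably stable quantum thermal phases of matter*, arXiv:2612.17294.
11. S. X. Cui et al., *Kitaev's quantum double model as an error correcting code*, Quantum 4, 331 (2020).
12. Y. Qiu, Z. Wang, *Ground subspaces of topological phases of matter as error correcting codes*, Ann. Phys. 422, 168318 (2020).
13. D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, *A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems*, Commun. Math. Phys. 354, 809 (2017).
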